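\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bwr}{\boldsymbol{\wr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\title{The wreath product of $\Z$ with $\Z$ has compression exponent $\frac{p}{2p-1}$\\ in every Banach space of supremal type $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The compression exponent of a finitely generated group in a metric space $X$ is the supremum of those $\alpha$ for which some Lipschitz mapping into $X$ keeps points at distance $t$ at least a constant times $t^\alpha$ apart. Austin, Naor and Peres used Markov type to prove that $\Z\bwr\Z$ has exponent $\frac23$ in Hilbert space. We determine the exponent in every infinite dimensional Banach space: it is $\frac{p}{2p-1}$, where $p$ is the supremal Rademacher type of the space. The upper bound holds in all metric spaces of Enflo type $p$. In Banach spaces of type $p$, and in Hadamard spaces when $p=2$, the compression is $O(t^{p/(2p-1)})$. Under Enflo type alone it can be larger by an arbitrary power of $\log t$, but by no more. The proofs rest on a lamplighter version of Enflo's inequality.
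\end{abstract}

\section{Introduction}

Suppose that $G$ is an infinite finitely generated group and that $d$ is a left-invariant word metric on $G$. The {\bf compression function} of a mapping $F$ from $G$ to a metric space $(X,d_X)$ is
$$
\rho_F(t)=\inf\big\{d_X(F(x),F(y)):\ d(x,y)\ge t\big\}.
$$
Following Guentner and Kaminker~\cite{GK04}, the {\bf compression exponent} $\alpha_X^*(G)$ is the supremum of those $\alpha\ge0$ such that $\rho_F(t)\ge ct^\alpha$ for some Lipschitz $F:G\to X$, some $c>0$ and all $t\ge1$.

For a finitely generated group $\Gamma$, the wreath product $\Gamma\bwr\Z$ consists of the pairs $(f,x)$, with $f:\Z\to\Gamma$ finitely supported and $x\in\Z$, multiplied by the rule $(f,x)(g,y)=(f(\cdot)g(\cdot-x),x+y)$. We use the standard generators. These either move the lamplighter $x$ by $\pm1$, or multiply the lamp $f(x)$ on the right by a generator of $\Gamma$. Write $\Z_{(1)}=\Z$ and $\Z_{(k+1)}=\Z_{(k)}\bwr\Z$.

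Arzhantseva, Guba and Sapir~\cite{AGS06} bounded the Hilbert compression exponent of $\Z\bwr\Z$ by $\frac34$, using cubes on which the lamplighter stands still. Austin, Naor and Peres~\cite{ANP09} replaced cubes by random walks. They proved that $\rho_F(t)=O(t^{2/3})$ for every Lipschitz mapping of $\Z\bwr\Z$ into a space of Markov type $2$ in the sense of Ball~\cite{Bal92}, and this matches the exponent of the embeddings of Naor and Peres~\cite{NP08}. By means of stable walks, Naor and Peres~\cite{NP11} then obtained the bound $\frac{p}{2p-1}$ for targets of Markov type $p\in[1,2]$, which is sharp for $L_p$. Brieussel and Zheng~\cite{BZ21} extended this computation to the equivariant $L_p$ exponent of $\Gamma\bwr\Z$.

These upper bounds say nothing about a target that has no Markov type $p>1$. By a recent theorem~\cite{OAI26}, this is the situation for every Banach space that is not superreflexive, including James' space of Rademacher type $2$~\cite{Jam78}. It is also the situation for those Hadamard spaces (complete CAT(0) spaces) that contain expanders~\cite{Kon12}. For general targets of type $p$, the best bound that we know of is $\frac{p+1}{2p}$, which comes from the cubes of~\cite{AGS06}; see~\cite[Lemma~7.8]{NP08}. Here we show that Markov type is not needed.

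Let $\e$ be uniformly distributed on $\{-1,1\}^m$. A Banach space $X$ has {\bf type} $p\in[1,2]$ with constant $T$ if $\E\|\sum_j\e_jx_j\|^p\le T^p\sum_j\|x_j\|^p$ for all $m$ and all $x_1,\dots,x_m\in X$. The supremum of these $p$ is denoted $p_X$. Put
$$
\gamma_k(p)=p\Big(1-\big(1-\tfrac1p\big)^k\Big),\qquad\text{so that}\qquad \gamma_1(p)=1,\quad \gamma_{k+1}(p)=1+\big(1-\tfrac1p\big)\gamma_k(p).
$$

\begin{thm}\label{thm:exponent}
Every infinite dimensional Banach space $X$ satisfies
$$
\alpha_X^*(\Z\bwr\Z)=\frac{p_X}{2p_X-1}.
$$
More generally, $\alpha_X^*(\Z_{(k)})=1/\gamma_k(p_X)$ for every $k\ge 1$.
\end{thm}

The upper bound is a metric phenomenon. If $X$ is a metric space and $u,v:\{-1,1\}^m\to X$, write $d_p(u,v)=(\E\, d_X(u(\e),v(\e))^p)^{1/p}$. For $J\subseteq\{1,\dots,m\}$, let $\e^J$ be obtained from $\e$ by reversing the signs in $J$, and set $u^J(\e)=u(\e^J)$. We abbreviate $u^j=u^{\{j\}}$ and $u^-=u^{\{1,\dots,m\}}$. The space $X$ has {\bf Enflo type} $p$ with constant $T\ge1$ if, for all $m$ and $u$,
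$$
d_p(u,u^-)^p\le T^p\sum_{j=1}^m d_p(u,u^j)^p.
$$
Markov type $p$ implies Enflo type $p$~\cite{NS02}. So does Rademacher type $p$, by the theorem of Ivanisvili, van Handel and Volberg~\cite{IVV20}. Hadamard spaces have Enflo type $2$ with constant $1$, by the quadrilateral inequality and Enflo's induction~\cite{Enf69}.

\begin{thm}\label{thm:upper}
Let $1<p\le2$ and let $F:\Z\bwr\Z\to X$ be Lipschitz. The following hold as $t\to\infty$.
\begin{itemize}
\item[(a)] If $X$ is a metric space of Enflo type $p$, then $\rho_F(t)=O\big(t^{\frac{p}{2p-1}}(\log t)^B\big)$, where $B$ depends only on $p$ and on the Enflo type constant.
\item[(b)] If $X$ is a Banach space of type $p$, or if $p=2$ and $X$ is a Hadamard space, then $\rho_F(t)=O\big(t^{\frac{p}{2p-1}}\big)$.
\item[(c)] If $X$ is a superreflexive Banach space of type $p$, then $\rho_F(t)=o\big(t^{\frac{p}{2p-1}}\big)$.
\end{itemize}
\end{thm}

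The differences between these three cases are real.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[(a)] For every $1<p\le2$ and every $B>0$ there are a metric space $X$ of Enflo type $p$ and a Lipschitz mapping $F:\Z\bwr\Z\to X$ with $\rho_F(t)\ge t^{\frac{p}{2p-1}}(\log t)^B$ for all large $t$.
\item[(b)] If a Banach space $X$ is not superreflexive, then some Lipschitz $F:\Z\bwr\Z\to X$ satisfies $\rho_F(t)\ge t^{\frac{p_X}{2p_X-1}}$ for all $t\ge1$. There is also a Lipschitz mapping into a Hadamard space with $\rho_F(t)\ge t^{2/3}$.
\end{itemize}
\end{thm}

Thus the estimate $O(t^{2/3})$ of~\cite{ANP09} survives when Markov type is replaced by Rademacher type, while under Enflo type it fails by exactly a power of the logarithm. Moreover, an infinite dimensional Banach space of type $2$ attains the exponent $\frac23$ if and only if it is not superreflexive. This may be compared with the characterization of superreflexivity through bi-Lipschitz embeddings of lamplighter groups with two-valued lamps~\cite{OR19}.

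Our main tool is a form of Enflo's inequality in which the function is allowed to change between one coordinate direction and the next.

\begin{prop}\label{prop:main}
Let $1<p\le2$ and let $X$ be a metric space of Enflo type $p$ with constant $T$. There are $B,C\ge0$, depending only on $p$ and $T$, with the following property. If $u_1,\dots,u_m:\{-1,1\}^m\to X$ satisfy $d_p(u_j,u_{j+1})\le1$ for all $j<m$, then
\begin{equation}\label{eq:main}
d_p(u_1,u_1^-)\le Cm+C(1+\log m)^B\Big(\sum_{j=1}^m d_p(u_j,u_j^j)^p\Big)^{1/p}.
\end{equation}
If $X$ is a Banach space of type $p$, or if $p=2$ and $X$ is a Hadamard space, one can take $B=0$.
\end{prop}

Parts (a) and (b) of Theorem~\ref{thm:upper} follow at once. Let $F$ be $1$-Lipschitz and let $h$ be a positive integer. Regard $h\e$ as a lamp configuration supported on $\{1,\dots,m\}$, and take $u_j(\e)=F(h\e,j)$. The lamplighter stands at $j$ when the $j$th lamp is changed, so $d_p(u_j,u_j^j)\le2h$. Hence
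$$
\rho_F(2mh)\le Cm+2C(1+\log m)^Bm^{1/p}h,
$$
and it remains to choose $h=\lceil m^{1-1/p}\rceil$.

The Banach space case of Proposition~\ref{prop:main} uses the smoothing identity of~\cite{IVV20}, together with an argument that bounds the best constant in terms of half of itself. The embeddings behind Theorem~\ref{thm:exponent} and Theorem~\ref{thm:sharp}(b) are adaptations of those in~\cite{NP08}. Below, $\lesssim$ denotes an inequality up to a factor that depends only on fixed parameters such as $p$, $k$ and $T$.

\section{Proof of Proposition~\ref{prop:main}}\label{sec:main}

\subsection{Metric spaces of Enflo type $p$}

We may assume that $m=2^n$ with $n\ge1$, by adding dummy variables and repeating $u_m$. Let $\mathcal D_i$ be the partition of $\{1,\dots,m\}$ into $2^i$ intervals of equal length, and define
$$
\Delta(J)=d_p\big(u_{\min J},u_{\min J}^J\big),\qquad S_i=\Big(\sum_{J\in\mathcal D_i}\Delta(J)^p\Big)^{1/p}.
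$$
We have to bound $S_0$ in terms of $S_n$.

Let $i<i'\le n$ and $J\in\mathcal D_i$. For fixed $\e$, reversing the signs on unions of the intervals $J'\in\mathcal D_{i'}$ contained in $J$ produces a cube of dimension $2^{i'-i}$. Apply Enflo's inequality to $u_{\min J}$ on this cube and average over $\e$. Since $d_p(u_{\min J},u_{\min J'})\le2^{n-i}$, we get
$$
\Delta(J)^p\le T^p\sum_{J'\subseteq J}d_p\big(u_{\min J},u_{\min J}^{J'}\big)^p\le T^p\sum_{J'\subseteq J}\big(\Delta(J')+2^{n-i+1}\big)^p.
$$
Summing over $J$ and using Minkowski's inequality,
\begin{equation}\label{eq:recursion}
S_i\le TS_{i'}+2Tm\,2^{i'/p-i}.
\end{equation}

Put $\lambda=(1+p)/2\in(1,p)$, $i_0=0$ and $i_{l+1}=\min\{n,\lfloor\lambda i_l\rfloor+1\}$. If $l\ge1$ and $i_l<n$, then $i_l\ge\lambda^{l-1}$. So the sequence reaches $n$ in at most $2+\log_\lambda n$ steps. Also $i_{l+1}/p-i_l\le1-(1-\lambda/p)i_l$. Iterating~\eqref{eq:recursion} along this sequence gives
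$$
S_0\le T^{2+\log_\lambda n}S_n+4m\Big(T+\sum_{l=1}^\infty T^{l+1}2^{-(1-\lambda/p)\lambda^{l-1}}\Big).
$$
The series converges, so~\eqref{eq:main} holds with $B=\log_\lambda T$.

\subsection{Hadamard spaces}

The mappings $\{-1,1\}^m\to X$, with the metric $d_2$, form a Hadamard space, on which the operations $u\mapsto u^j$ are commuting isometries. Let $h_j=d_2(u_j,u_j^j)$ and $\mathcal C_j=\{u:\ d_2(u,u^j)\le h_j\}$. This set contains $u_j$, is closed and convex~\cite[II.6.2]{BH99}, and is invariant under all the sign changes. The nearest point projection $\Pi_j$ onto $\mathcal C_j$ therefore commutes with the sign changes. As $\Pi_j$ is $1$-Lipschitz~\cite[II.2.4]{BH99}, it maps each $\mathcal C_i$ into itself.

Define $v_m=u_m$ and $v_j=\Pi_jv_{j+1}$ for $j<m$. Then $v_1\in\mathcal C_1\cap\dots\cap\mathcal C_m$. Since $\Pi_ju_j=u_j$, we have $d_2(v_j,u_j)\le d_2(v_{j+1},u_{j+1})+1$, so $d_2(v_1,u_1)\le m$. Enflo's inequality for $v_1$ now yields
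$$
d_2(u_1,u_1^-)\le2m+d_2(v_1,v_1^-)\le2m+\Big(\sum_{j=1}^mh_j^2\Big)^{1/2}.
$$

\subsection{Banach spaces}

We work on a product $\Omega=\Omega_1\times\dots\times\Omega_m$ of finite probability spaces, and write $\|\cdot\|_p$ for the norm of $L_p(\Omega;X)$. Let $E_j$ be the operator that averages over the $j$th coordinate, and put
$$
D_j=I-E_j,\qquad E_S=\prod_{j\in S}E_j,\qquad P_s=\prod_{j=1}^m(I-sD_j)\quad(0\le s\le1).
$$
All these operators commute, and $E_S$ and $I-sD_j$ are contractions. The operator $P_s$ resamples each coordinate independently with probability $s$; in particular $P_1=\E$. The following statement contains the remaining case of Proposition~\ref{prop:main}, because on the cube $d_p(u,u^-)\le2\|u-\E u\|_p$ and $d_p(u,u^j)=2\|D_ju\|_p$.

\begin{prop}\label{prop:banach}
Let $X$ be a Banach space of type $p\in(1,2]$ with constant $T\ge1$. There is $C=C(p,T)$ such that all $u_1,\dots,u_m:\Omega\to X$ satisfy
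\begin{equation}\label{eq:banach}
\|u_1-\E u_1\|_p\le C(L+H),\qquad\text{where}\quad L=\sum_{j=1}^{m-1}\|u_{j+1}-u_j\|_p,\quad H=\Big(\sum_{j=1}^m\|D_ju_j\|_p^p\Big)^{1/p}.
\end{equation}
\end{prop}

When all the $u_j$ are equal, this is the inequality of~\cite{IVV20}, apart from the constant. The next lemma is the key computation of that paper, in a form that will also serve in Section~\ref{sec:example}.

\begin{lem}\label{lem:smooth}
Let $X$ be a normed space and let $g_1,\dots,g_m:\Omega\to X$ satisfy $E_jg_j=0$. Suppose that $c_1,\dots,c_m:\Omega\to[0,\infty)$ are such that
$$
\E_\e\Big\|\sum_{j\in S}\e_jg_j(\omega)\Big\|^p\le\sum_{j\in S}c_j(\omega)^p
$$
for all $\omega\in\Omega$ and $S\subseteq\{1,\dots,m\}$. Then for $0<s\le1$,
$$
\Big\|P_s\sum_jg_j\Big\|_p\le\frac{(2s(1-s))^{1/p}}{s}\Big(\sum_j\E c_j^p\Big)^{1/p}.
$$
\end{lem}

\begin{proof}
Let $\xi_j,\xi_j'$ be independent $\{0,1\}$-valued variables of mean $s$, independent of $\omega$. Obtain $\tilde\omega$ from $\omega$ by resampling the coordinates with $\xi_j=1$. Then $\tilde\omega$ has the law of $\omega$ and is independent of $\xi$. Since $E_jg_j=0$, we have $\E[\xi_jg_j(\tilde\omega)\mid\omega]=0$, and hence
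$$
P_sg_j(\omega)=\E\big[(1-\xi_j/s)g_j(\tilde\omega)\mid\omega\big].
$$
Two applications of Jensen's inequality give
$$
s^p\Big\|P_s\sum_jg_j\Big\|_p^p\le\E\Big\|\sum_j(s-\xi_j)g_j(\omega)\Big\|^p\le\E\Big\|\sum_j(\xi_j'-\xi_j)g_j(\omega)\Big\|^p.
$$
Given the set $S=\{j:\xi_j\ne\xi_j'\}$, the nonzero coefficients on the right are independent uniform signs. Each $j$ lies in $S$ with probability $2s(1-s)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:banach}]
{\em Step 1: two preliminary bounds.} Let $Q_j=\prod_{i\le j}(I-sD_i)$, with $Q_0=I$. Then $Q_{j-1}-Q_j=sQ_{j-1}D_j$, and summation by parts gives
\begin{equation}\label{eq:telescope}
u_1-P_su_1=s\sum_{j=1}^mQ_{j-1}D_ju_j-\sum_{j=1}^{m-1}(Q_j-Q_m)(u_{j+1}-u_j).
\end{equation}
The last sum has norm at most $2L$. Therefore
\begin{equation}\label{eq:high}
\|u_1-P_su_1\|_p\le2L+s\sum_j\|D_ju_j\|_p.
\end{equation}
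Next, take~\eqref{eq:telescope} with parameter $1$ and apply $P_s$ to both sides. The functions $g_j=E_1\cdots E_{j-1}D_ju_j$ satisfy $E_jg_j=0$ and $\|g_j\|_p\le\|D_ju_j\|_p$. Lemma~\ref{lem:smooth}, with $c_j(\omega)=T\|g_j(\omega)\|$, shows that
\begin{equation}\label{eq:low}
\|P_su_1-\E u_1\|_p\le2L+2Ts^{\frac1p-1}H.
\end{equation}

Fix $n$, and let $\kappa$ be the least constant for which~\eqref{eq:banach} holds on all products with at most $n$ factors. It is finite, by~\eqref{eq:high} with $s=1$. We will bound $\kappa$ independently of $n$.

We use the following observation twice. Suppose that $\|u_1-\E u_1\|_p\le aL+bH$ holds on all products with at most $n$ factors. Let $m\le n$ and let $S\subseteq\{1,\dots,m\}$ be nonempty. Freeze the coordinates outside $S$, apply the assumed inequality to $(u_j)_{j\in S}$, and take the $L_p$ norm in the frozen coordinates. By Minkowski's inequality,
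\begin{equation}\label{eq:subset}
\|(I-E_S)u_{\min S}\|_p\le aL_S+bH_S,
\end{equation}
where $L_S=\sum_{\min S\le j<\max S}\|u_{j+1}-u_j\|_p$ and $H_S=(\sum_{j\in S}\|D_ju_j\|_p^p)^{1/p}$.

\medskip
{\em Step 2: halving the coefficient of $L$.} Fix an integer $K$ with $K^{1-1/p}\ge16T$. Cut $[0,L]$ into $K$ equal pieces, and group the indices $j$ according to the piece that contains $\sum_{i<j}\|u_{i+1}-u_i\|_p$. This partitions $\{1,\dots,m\}$ into at most $K$ intervals $J$, each with $L_J\le L/K$. By~\eqref{eq:subset}, the numbers $\beta_J=\|(I-E_J)u_{\min J}\|_p$ satisfy $\beta_J\le\kappa(L/K+H_J)$. Hence
$$
\sum_J\beta_J\le\kappa(L+KH),\qquad\Big(\sum_J\beta_J^p\Big)^{1/p}\le\kappa\big(K^{\frac1p-1}L+H\big).
$$
Now regard $\Omega$ as the product of the spaces $\prod_{j\in J}\Omega_j$, and consider the sequence $(u_{\min J})_J$. It begins with $u_1$, and the norms of its increments add up to at most $L$. Add~\eqref{eq:high} and~\eqref{eq:low} for this sequence, with $s=\frac14$. Since $s^{1/p-1}\le2$, we obtain
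\begin{equation}\label{eq:half}
\|u_1-\E u_1\|_p\le4L+\frac\kappa4(L+KH)+4T\kappa\big(K^{\frac1p-1}L+H\big)\le\Big(4+\frac\kappa2\Big)L+\kappa AH,
\end{equation}
where $A=K/4+4T$.

\medskip
{\em Step 3: halving the coefficient of $H$.} Inequality~\eqref{eq:half} holds on all products with at most $n$ factors. Use it in~\eqref{eq:subset}, and recall that $\|u_1-u_{\min S}\|_p\le L$. We find that every $S$ satisfies
$$
\|u_1-E_Su_1\|_p\le\Big(6+\frac\kappa2\Big)L+\kappa AH_S.
$$
Let $S$ contain each index independently with probability $s=(2A)^{-p}$. The mean of $E_S$ is $P_s$, and the mean of $H_S$ is at most $s^{1/p}H=H/(2A)$. Thus $\|u_1-P_su_1\|_p\le6L+\frac\kappa2(L+H)$. Adding~\eqref{eq:low},
$$
\|u_1-\E u_1\|_p\le\frac\kappa2(L+H)+8L+2T(2A)^{p-1}H.
$$
By the minimality of $\kappa$, this gives $\kappa\le\frac\kappa2+\max\{8,2T(2A)^{p-1}\}$. As $\kappa$ is finite, $\kappa\le\max\{16,4T(2A)^{p-1}\}$.
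\end{proof}

\section{Proofs of Theorem~\ref{thm:exponent} and Theorem~\ref{thm:sharp}(b)}\label{sec:exponent}

In this section $\gamma_k=\gamma_k(p)$. For $z=(f,x)$ and $z'=(f',x')$ in $\Gamma\bwr\Z$, let $r(z,z')$ be the diameter of the set $\{x,x'\}\cup\{y:f(y)\ne f'(y)\}$. At most $r(z,z')+1$ lamps differ, and
\begin{equation}\label{eq:word}
\sum_yd(f(y),f'(y))\le d(z,z')\le2r(z,z')+\sum_yd(f(y),f'(y)).
\end{equation}

\subsection{The upper bound}

Let $X$, $p$ and $B$ be as in Proposition~\ref{prop:main}. We claim that for every $k\ge1$ and $R\ge1$ there is a random pair $(U,V)$ of elements of $\Z_{(k)}$, taking finitely many values, such that $d(U,V)\ge R^{\gamma_k}$ always, and
\begin{equation}\label{eq:pair}
\big(\E\,d_X(F(U),F(V))^p\big)^{1/p}\lesssim R(1+\log R)^{(k-1)B}
\end{equation}
for every $1$-Lipschitz $F:\Z_{(k)}\to X$.

For $k=1$ take $(0,\lceil R\rceil)$. To pass from $k$ to $k+1$, let $m=\lceil R\rceil$, and let $(U_j(1),U_j(-1))$, $1\le j\le m$, be independent copies of the pair for $\Z_{(k)}$ with parameter $R^{1-1/p}$. Let $f_\e$ be the configuration with $f_\e(j)=U_j(\e_j)$ for $1\le j\le m$ and trivial lamps elsewhere. The new pair is $((f_\e,1),(f_{-\e},1))$. By~\eqref{eq:word}, its distance is at least $mR^{(1-1/p)\gamma_k}\ge R^{\gamma_{k+1}}$.

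Given a $1$-Lipschitz $F:\Z_{(k+1)}\to X$, apply~\eqref{eq:main} to $u_j(\e)=F(f_\e,j)$ for fixed values of the $U_j(\pm1)$, and then take the $L_p$ norm over these values. When the lamplighter is at $j$ and the other lamps are frozen, $F$ is a $1$-Lipschitz function of the $j$th lamp. So the inductive hypothesis gives
$$
\big(\E\,d_p(u_j,u_j^j)^p\big)^{1/p}\lesssim R^{1-1/p}(1+\log R)^{(k-1)B}.
$$
This proves~\eqref{eq:pair} for $k+1$.

It follows that every Lipschitz $F:\Z_{(k)}\to X$ satisfies
\begin{equation}\label{eq:iterated}
\rho_F(t)=O\big(t^{1/\gamma_k}(\log t)^{(k-1)B}\big).
\end{equation}
For a Banach space with $p_X>1$, let $p\uparrow p_X$ to obtain the upper bound in Theorem~\ref{thm:exponent}. If $p_X=1$, that bound is $\alpha_X^*\le1$, which is trivial.

\subsection{The lower bound}

We use the standard description of a lamplighter group by two trees; see for example~\cite{BMSZ21}. Let $\T^-$ be the tree whose vertices are the pairs $(x,f|_{(-\infty,x)})$, with $(x,f|_{(-\infty,x)})$ joined to $(x-1,f|_{(-\infty,x-1)})$. Define $\T^+$ symmetrically, using $f|_{(x,\infty)}$. Each $z\in\Gamma\bwr\Z$ has an image in both trees, and the two tree distances between $z$ and $z'$ add up to $2r(z,z')$.

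\begin{lem}\label{lem:trees}
For $1\le p\le2$ and $k\ge1$ there is a Lipschitz mapping $\Phi_k$ of $\Z_{(k)}$ into an $\ell_p$-product of countably many countable trees, with $\rho_{\Phi_k}(t)\gtrsim t^{1/\gamma_k}$. The target of $\Phi_2$ is contained in $\T^-\times\T^+\times\ell_p$.
\end{lem}

\begin{proof}
Let $\Phi_1$ be the identity of $\Z$, and let $\Phi_{k+1}(f,x)$ consist of the images of $(f,x)$ in $\T^-$ and $\T^+$ together with the sequence $(\Phi_k(f(y)))_{y\in\Z}$. Checking on generators shows that $\Phi_{k+1}$ is Lipschitz. If $z\ne z'$, the distance $D$ between their images is at least $1$, and $r=r(z,z')\lesssim D$. Since $\gamma_k\le p$, the inductive hypothesis, \eqref{eq:word} and H\"older's inequality give
$$
d(z,z')\lesssim r+(r+1)^{1-\gamma_k/p}D^{\gamma_k}\lesssim D^{\gamma_{k+1}}.\qedhere
$$
\end{proof}

Trees embed into $\ell_p$ with exponent arbitrarily close to $1$, by the following well-known construction~\cite{Bou86,GK04}. Fix $0<\theta<1-1/p$, or $\theta=0$ if $p=1$. Send a vertex $v$ to the function on edges that equals $i^\theta$ on the $i$th edge of the path from $v$ to the root, and vanishes off this path. This mapping is Lipschitz because $\sum_i(i^\theta-(i-1)^\theta)^p<\infty$; for $p=1$ it is an isometry. Its compression is $\gtrsim t^\beta$, where $\beta=\theta+1/p\le1$, and the constants do not depend on the tree. Apply it in every coordinate of $\Phi_k$. Since $\sum_ia_i^\beta\ge(\sum_ia_i)^\beta$ for $a_i\ge0$, we get $\alpha_{\ell_p}^*(\Z_{(k)})\ge1/\gamma_k(p)$.

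Two theorems transfer this to an arbitrary infinite dimensional Banach space $X$. By Maurey and Pisier~\cite{MP76}, $X$ contains a $2$-isomorphic copy of $\ell_{p_X}^n$ for every $n$. By Ostrovskii~\cite{Ost12}, a locally finite metric space embeds bi-Lipschitzly into $X$ as soon as its finite subsets embed into $X$ with uniformly bounded distortion. The images of our embeddings are locally finite, so taking $p=p_X$ completes the proof of Theorem~\ref{thm:exponent}.

For Theorem~\ref{thm:sharp}(b), suppose that $X$ is not superreflexive, and let $p=p_X$. By Ostrovskii's theorem, it suffices to embed $\T_1\times\T_2\times\ell_p^n$ into $X$ with bounded distortion, for arbitrary finite trees $\T_1,\T_2$. Finite trees embed into every non-superreflexive space with distortion bounded by a universal constant~\cite{Bou86}. (Bourgain treats binary trees; any finite tree embeds into one of these with distortion at most $2$.) Furthermore, for each finite dimensional $Y\subseteq X$ there is a closed subspace $Y'$ of finite codimension with $\|y+y'\|\ge\frac12\|y\|$ for all $y\in Y$ and $y'\in Y'$, and $Y'$ is again not superreflexive. So we may embed $\ell_p^n$ first, then $\T_1$ and then $\T_2$, each time into such a subspace for the span of what has already been used. The sum of the three embeddings has bounded distortion. Finally, for $p=2$ the product $\T^-\times\T^+\times\ell_2$, with the edges of the trees filled in, is a Hadamard space. Rescaling removes the constant factors. \qed

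\section{Proof of Theorem~\ref{thm:upper}(c)}

Let $G=\Z\bwr\Z$, with generators $a=(\delta_0,0)$ and $\tau=(0,1)$. By Enflo's renorming theorem~\cite{Enf72}, we may assume that $X$ is uniformly convex. We also assume that $F$ is $1$-Lipschitz.

We first pass to a cocycle, as in~\cite[Theorem~9.1]{NP11}. Choose finite sets $A_n\subseteq G$ with $|A_ng\triangle A_n|/|A_n|\to0$ for all $g\in G$, and a free ultrafilter $\mathcal U$. On bounded functions $\phi:G\to X$, consider the seminorm given by
$$
\|\phi\|^p=\lim_{\mathcal U}\frac1{|A_n|}\sum_{x\in A_n}\|\phi(x)\|^p,
$$
and let $Y$ be the associated Banach space. It is a subspace of an ultraproduct of the spaces $\ell_p^{|A_n|}(X)$, so it has type $p$ and is uniformly convex~\cite{Day41}. The formula $(\pi(g)\phi)(x)=\phi(xg)$ defines an isometric representation on $Y$. The vectors $b(g)\in Y$ given by $b(g)(x)=F(xg)-F(x)$ satisfy
$$
b(gh)=b(g)+\pi(g)b(h),\qquad\rho_F(d(g,e))\le\|b(g)\|\le d(g,e).
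$$
By the mean ergodic theorem, $b(\tau^n)/n=\frac1n\sum_{i=0}^{n-1}\pi(\tau^i)b(\tau)$ converges in norm to a vector $v$ fixed by $\pi(\tau)$.

\begin{lem}
The vector $v$ is fixed by all of $\pi(G)$.
\end{lem}

\begin{proof}
Let $a_n=\tau^na\tau^{-n}$ and $y_n=v-\pi(a_n)v=\pi(\tau^n)y_0$. We must show that $y_0=0$. The relation $a_n\tau^n=\tau^na$ gives
$$
b(a_n)=(I-\pi(a_n))b(\tau^n)+\pi(\tau^n)b(a)=ny_n+o(n).
$$
The relation $aa_n=a_na$ gives $(I-\pi(a))b(a_n)=(I-\pi(a_n))b(a)$, which is bounded in $n$. Hence $(I-\pi(a))y_n\to0$. The limit $\bar y=\lim_N\frac1N\sum_{n=0}^{N-1}y_n$ exists by the mean ergodic theorem, and it is fixed by $\pi(\tau)$ and $\pi(a)$, hence by $\pi(G)$.

Let $\mathcal K$ be the closed convex hull of $\pi(G)v$. Then $v-\bar y=\lim_N\frac1N\sum_{n=0}^{N-1}\pi(a_n)v\in\mathcal K$. Applying $\pi(g)$ and taking convex hulls, we see that $\mathcal K-\bar y\subseteq\mathcal K$. Since $\mathcal K$ is bounded, $\bar y=0$. Thus $v$ is a limit of averages of the vectors $\frac12(v+\pi(a_n)v)$. Now $\|\pi(a_n)v\|=\|v\|$ and $\|v-\pi(a_n)v\|=\|y_0\|$ for every $n$. If $y_0\ne0$, uniform convexity would bound the norms of all these midpoints by $(1-\delta)\|v\|$ for some $\delta>0$, which is impossible.
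\end{proof}

It follows that $\tilde b(f,x)=b(f,x)-xv$ is again a cocycle, so that $\|\tilde b(g)-\tilde b(g')\|=\|\tilde b(g^{-1}g')\|$. It satisfies $\|\tilde b(\tau)\|\le2$ and $\|\tilde b(\tau^n)\|=o(n)$, and it agrees with $b$ on the elements $(f,0)$.

Fix $\eta>0$ and choose $R\geq 1$ with $\|\tilde b(\tau^R)\|\le\eta R$. Let $m$ be a multiple of $R$, let $h=\lceil\eta m^{1-1/p}\rceil$, and put $u_j(\e)=\tilde b(h\e,j)$. Divide $\{1,\dots,m\}$ into intervals $J$ of length $R$, and let $C$ be the constant of Proposition~\ref{prop:banach} for $Y$. By~\eqref{eq:subset},
$$
\|(I-E_J)u_{\min J}\|_p\le C(2R+R^{1/p}h).
$$
Apply Proposition~\ref{prop:banach} once more, with the intervals $J$ as factors, to the sequence $(u_{\min J})_J$. Its increments have norm at most $\eta R$, so
$$
\tfrac12\rho_F(2mh)\le\|u_1-\E u_1\|_p\le C\eta m+C^2m^{1/p}\big(2R^{1-1/p}+h\big).
$$
For large $m$ the right side is at most $(C+2C^2)\eta m$. Hence $\rho_F(\eta m^{2-1/p})\le C'\eta m$ for all large multiples $m$ of $R$, with $C'$ independent of $\eta$. Since $\rho_F$ is non-decreasing,
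$$
\limsup_{t\to\infty}\ t^{-\frac{p}{2p-1}}\rho_F(t)\le C'\eta^{\frac{p-1}{2p-1}}.
$$
Let $\eta\to0$. \qed

\section{Proof of Theorem~\ref{thm:sharp}(a)}\label{sec:example}

We construct a new metric on $\Z\bwr\Z$, and take $F$ to be the identity. The metric uses norms on lamp configurations that do not have type $p$ with a uniform constant. Enflo type will hold nevertheless, because the short edges at a vertex of a cube can only change lamps near one position of the lamplighter.

Write $q=p/(p-1)\ge2$ and $\alpha=p/(2p-1)$, so that $1/\alpha=1+1/q$ and $(1-\alpha)q=\alpha$. Put
$$
A=4+\frac{B+1}{\alpha},\qquad w(s)=\big(\log(e+1/s)\big)^{-A}\quad(s>0).
$$
Implicit constants in this section depend only on $p$ and $A$. The function $w$ is increasing and at most $1$. It satisfies $w(s^{1/p})\le2^Aw(s)$, because $e+1/s\le(e+s^{-1/p})^p$. For $M\ge1$, $x\in\Z$ and finitely supported $g:\Z\to\C$, define the norms
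$$
\|g\|_{M,x}=M^{1/q}\Big(\sum_yw\Big(\frac{|y-x|+1}{M}\Big)^p|g(y)|^p\Big)^{1/p},\qquad
\|g\|_{M}=\inf\Big\{\sum_x\|g_x\|_{M,x}:\ g=\sum_xg_x\Big\},
$$
where the infimum is over finite decompositions. Clearly $\|g\|_M\le\|g\|_{M,x}$ for every $x$.

\begin{lem}\label{lem:norm}
Suppose that $|g|\le1$ and $N=\sum_y|g(y)|^p>0$. Then
\begin{equation}\label{eq:normlower}
\|g\|_M\gtrsim M^{1/q}N^{1/p}w(N/M).
\end{equation}
If in addition $g$ is supported on $[x-r,x+r]$, then
\begin{equation}\label{eq:normlocal}
\|g\|_{M,x}\lesssim r+1+\|g\|_M.
\end{equation}
\end{lem}

\begin{proof}
For $0<s\le N$ we have $w(s/M)^{-1}\le w(N/M)^{-1}(1+\log(N/s))^A$. Separating the sites with $|y-x|+1\ge N$ from the others, we get for every $x$
$$
\sum_y|g(y)|^pw\Big(\frac{|y-x|+1}{M}\Big)^{-q}\le Nw(N/M)^{-q}+2\int_0^Nw(s/M)^{-q}\,ds\lesssim Nw(N/M)^{-q}.
$$
If $g=\sum_xg_x$, H\"older's inequality now gives
$$
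N\le\sum_x\sum_y|g(y)|^{p-1}|g_x(y)|\lesssim\frac{N^{1/q}}{M^{1/q}w(N/M)}\sum_x\|g_x\|_{M,x},
$$
which is~\eqref{eq:normlower}.

Under the support assumption, $\|g\|_{M,x}\le M^{1/q}N^{1/p}w((r+1)/M)$. If $M^{1/q}N^{1/p}\le r+1$, then~\eqref{eq:normlocal} follows because $w\le1$. Otherwise $(r+1)/M\le(N/M)^{1/p}$, so $w((r+1)/M)\le2^Aw(N/M)$, and~\eqref{eq:normlocal} follows from~\eqref{eq:normlower}.
\end{proof}

For $j\ge1$ let $M_j=(2^jj^A)^q$, and for $z=(f,x)$ let $\Theta_j(z)$ be the finitely supported function $y\mapsto\frac12(\exp(\mathrm{i}f(y)/2^j)-1)$. Define
$$
d_0(z,z')=r(z,z')+\|f-f'\|_{\ell_p},\qquad
d_*(z,z')^p=d_0(z,z')^p+\sum_{j=1}^\infty\frac1{j^2}\|\Theta_j(z)-\Theta_j(z')\|_{M_j}^p.
$$
Moving the lamplighter does not change $\Theta_j$. Changing the current lamp by $1$ moves $\Theta_j$ by at most $M_j^{1/q}w(1/M_j)2^{-j}\le1$, since $\log M_j\ge j$. So $d_*$ is a metric and $d_*\lesssim d$.

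\medskip
{\em The metric $d_*$ has Enflo type $p$.} Finite trees embed with bounded distortion into James' space, so trees have Enflo type $p$ by~\cite{IVV20}. Hence so does $d_0$, which is equivalent to the metric induced from $\T^-\times\T^+\times\ell_p$.

Let $\phi:\{-1,1\}^n\to\Z\bwr\Z$, and let $x(\e)$ be the position of the lamplighter in $\phi(\e)$. Fix $j$, and write $M=M_j$ and $u=\Theta_j\circ\phi$. Since $D_i^2=D_i$, differentiation of $P_s$ gives
$$
u-\E u=\int_0^1\frac1{1-s}P_s\sum_{i=1}^nD_iu\,ds.
$$
Each $\|\cdot\|_{M,x}$ is a weighted $\ell_p$ norm, so it has type $p$ with constant $1$, and it dominates $\|\cdot\|_M$. Lemma~\ref{lem:smooth} therefore applies in the norm $\|\cdot\|_M$, with $g_i=D_iu$ and $c_i(\e)=\|D_iu(\e)\|_{M,x(\e)}$. As $\int_0^1(s(1-s))^{1/p-1}ds<\infty$, we conclude that
$$
\E\|u(\e)-u(-\e)\|_M^p\lesssim\sum_{i=1}^n\E\|u(\e)-u^i(\e)\|_{M,x(\e)}^p.
$$
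The function $u(\e)-u^i(\e)$ is bounded by $1$, and is supported within distance $r(\phi(\e),\phi^i(\e))$ of $x(\e)$. Also $r+1\le2d_0$ on pairs of distinct points. So~\eqref{eq:normlocal} gives
$$
\E\|u(\e)-u(-\e)\|_M^p\lesssim\sum_{i=1}^n\E\Big[d_0(\phi(\e),\phi^i(\e))^p+\|u(\e)-u^i(\e)\|_M^p\Big].
$$
Multiply by $j^{-2}$, sum over $j$, and add Enflo's inequality for $d_0$. The result is Enflo's inequality for $d_*$.

\medskip
{\em The compression bound.} Let $t=d(z,z')$ be large, and write $\ell=\log t$ and $D=d_*(z,z')$. Suppose, towards a contradiction, that $D\le t^\alpha\ell^B$. Then $r(z,z')\le t/4$, so $\sum_y|f(y)-f'(y)|\ge t/2$ by~\eqref{eq:word}. Hence there is $1\le j\le1+\log_2t$ such that the number $n$ of sites with $2^{j-1}\le|f(y)-f'(y)|<2^j$ satisfies $n2^j\gtrsim t/\ell$. The term $d_0$ in $d_*$ gives
\begin{equation}\label{eq:basic}
n\lesssim D\qquad\text{and}\qquad n^{1/p}2^j\lesssim D.
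\end{equation}
Dividing $n2^j\gtrsim t/\ell$ by each of these in turn shows that both $2^j$ and $n^{1/q}$ are $\gtrsim t^{1-\alpha}\ell^{-B-1}$. In particular, $j$ is comparable to $\ell$, and $n\gtrsim t^\alpha\ell^{-q(B+1)}$. Therefore
$$
\frac{M_j}{n}=\Big(\frac{j^An^{1/p}2^j}{n}\Big)^q\le\ell^{O(1)}.
$$
At the $n$ chosen sites, $|\Theta_j(z)-\Theta_j(z')|\ge\sin\frac14$. So~\eqref{eq:normlower} applies to this difference with $N\gtrsim n$, and $w(N/M_j)\gtrsim(\log\ell)^{-A}\gtrsim1/\ell$. We obtain
$$
D\gtrsim j^{-2/p}M_j^{1/q}n^{1/p}\ell^{-1}\gtrsim\ell^{A-3}n^{1/p}2^j.
$$
Multiplying by $D^{1/q}\gtrsim n^{1/q}$, which is part of~\eqref{eq:basic}, gives $D^{1/\alpha}\gtrsim\ell^{A-3}n2^j\gtrsim t\ell^{A-4}$. That is, $D\gtrsim t^\alpha\ell^{B+1}$, a contradiction for large $t$. \qed

\begin{remark}
By~\eqref{eq:iterated}, part (b) of Theorem~\ref{thm:upper} holds for $\Z_{(k)}$ with the exponent $1/\gamma_k(p)$. For $p=2$, the product of trees in Lemma~\ref{lem:trees} lies in a Hadamard space. Thus the best compression function of $\Z_{(k)}$ among all Hadamard spaces is, up to constants, exactly $t^{1/(2-2^{1-k})}$. The exponent is the Hilbertian one found in~\cite{ANP09,NP08}.\fin
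\end{remark}

\begin{remark}
The recursion~\eqref{eq:recursion} also works over $\Z^n$ for $n\ge2$. Let $F:(\Z/2\Z)\bwr\Z^n\to X$ be $1$-Lipschitz, where $X$ has Enflo type $p\le2$ with constant $T$, and fix an integer $b\ge2$. For a box $Q\subseteq\Z^n$ of side $b^i$, put the lamplighter at a corner of $Q$ and choose the lamps of a large box containing $Q$ uniformly at random. Let $\Delta_i$ be the supremum, over all such choices of boxes, of the $L_p$ norm of the displacement of $F$ when all the lamps of $Q$ are switched. Then $\Delta_0\le1$, and subdividing $Q$ gives $\Delta_i\le Tb^{n/p}(\Delta_{i-1}+2nb^i)$. Since $Tb^{n/p}\ge b$, it follows that
$$
\rho_F(b^{ni})\le\Delta_i\le(1+2nbi)(Tb^{n/p})^i.
$$
Letting $i\to\infty$ and then $b\to\infty$ bounds the compression exponent by $1/p$. Naor and Peres~\cite{NP11} showed that the $L_p$ exponent is $1/p$ for $1\le p\le2$. The transfer argument of Section~\ref{sec:exponent} therefore gives $\alpha_X^*((\Z/2\Z)\bwr\Z^n)=1/p_X$ for every infinite dimensional Banach space $X$.\fin
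\end{remark}

\begin{remark}
The argument of~\cite{ANP09} applies to every amenable group: if the random walk is at distance $\gtrsim t^\beta$ at time $t$ with probability bounded below, then the compression exponent in a space of Markov type $p$ is at most $1/(p\beta)$. Our proofs use the wreath product structure. We do not know whether this general bound remains true for all Banach spaces of Rademacher type $p$.\fin
\end{remark}

\end{document}
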